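\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm, top=3cm, bottom=3cm, right=2.5cm]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\let\geq\geqslant
\let\leq\leqslant
\let\epsilon\varepsilon

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
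\newtheorem{remark}[theorem]{Remark}

\title[Almost complex manifolds are factors of complex manifolds]
{Almost complex manifolds are factors of\\ compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed almost complex manifold becomes complex after multiplication by a compact complex manifold that depends only on its dimension. The integrable structure can be found in the homotopy class of the product structure. This solves the stable form of Yau's problem on the existence of complex structures. It also shows that a closed manifold is a factor of a compact complex manifold exactly when its stable tangent bundle admits a complex structure.
\end{abstract}

\maketitle

\section{Introduction}

An odd-dimensional sphere is not a complex manifold, but Calabi and Eckmann \cite{CE53} discovered that it becomes one when it is multiplied by a second odd-dimensional sphere. Their examples contain copies of $\R^{2n}$, $n\geq 3$, with compact holomorphic curves, and Di Scala, Kasuya and Zuddas \cite{DKZ17} found such structures on $\R^4$. These constructions suggest that topology puts few constraints on complex manifolds once the K\"ahler condition is dropped. One is led to ask whether the existence of an almost complex structure is the only one.

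For open manifolds there are general existence theorems, due to Gromov, Landweber and Adachi \cite{Gr70, La74, Ad79}, see also \cite{Sa25}. For closed $4$-manifolds the answer is negative \cite{VdV66}. Yau \cite{Ya93} asked whether every closed almost complex manifold of real dimension at least six is complex, and we refer to \cite{St25} for a survey. Taubes \cite{Ta92} realized all finitely presented groups as fundamental groups of compact complex threefolds, and Bosio and Meersseman \cite{BM06} realized arbitrary torsion in homology. Recently, complex structures have been announced on $S^6$ \cite{Al26, En26} and on $S^2\times S^4$ \cite{GFL26}. These results on closed manifolds either control a single invariant or concern particular manifolds.

The purpose of this paper is to show that the phenomenon found by Calabi and Eckmann occurs for all closed almost complex manifolds.

\begin{definition}
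A closed almost complex manifold $(M,J)$ is \emph{stably integrable} if there is a compact complex manifold $(F,J_F)$ such that $J\times J_F$ is homotopic to an integrable almost complex structure on $M\times F$.
\end{definition}

Recall that a \emph{stable complex structure} on $M$ is a complex structure on some bundle $TM\oplus\R^a$, up to homotopy and addition of trivial complex summands. An almost complex structure determines one, and so does a stable framing. By a solvmanifold we mean a compact quotient of a simply connected solvable Lie group by a lattice. Here is the main result.

\begin{theorem}\label{main}
For every $d\geq1$ there is a closed stably framed manifold $F_d$, the product of a sphere and a solvmanifold, with the following properties.
\begin{enumerate}
\item If $M$ is a closed $d$-manifold with a stable complex structure, then $M\times F_d$ has a complex structure that induces the product stable complex structure.
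\item If $d$ is even, then $F_d$ has a complex structure $J_F$ such that, for every closed almost complex manifold $(M,J)$ of real dimension $d$, the structure $J\times J_F$ is homotopic to an integrable one.
\end{enumerate}
In particular, every closed almost complex manifold is stably integrable.
\end{theorem}

\begin{remark}
There is no assumption on the fundamental group or on the Chern classes of $M$. Thus a negative answer to Yau's problem could only come from an obstruction that is destroyed by taking products with compact complex manifolds. The obstructions in real dimension four are all destroyed in this way.
\end{remark}

The complex structures come from the following proposition. We call a Lie group $G=G_u(\R)\rtimes\R_+^r$ acting on $V=\R^N$ a \emph{split affine group} if $G_u\rtimes\mathbf G_m^r$ is an algebraic group over $\Q$, with $G_u$ unipotent, and the action comes from an algebraic action by affine maps defined over $\Q$. Suppose that $G$ also acts by biholomorphisms on a complex manifold $Y$. A smooth map $s\colon X\to V\times Y$ is a \emph{transversal} for $G$ if $(x,g)\mapsto g\cdot s(x)$ is a local diffeomorphism $X\times G\to V\times Y$.

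\begin{proposition}\label{tube}
For every split affine group $G$ acting on $V$ there is a solvmanifold $\Sigma$, independent of $Y$, such that $X\times\Sigma$ is a complex manifold for every transversal $X\to V\times Y$.
\end{proposition}

Hence the problem is to find enough closed transversals. They will be boundaries of neighborhoods of attractors of one fixed flow, and the essential point is to prescribe their characteristic classes. For this we build a linear flow whose fastest growing directions form an arbitrary complex vector bundle.

Theorem~\ref{main} has these consequences.

\begin{corollary}\label{factor}
A closed manifold is a direct factor of a compact complex manifold if and only if it admits a stable complex structure. This is the case for all closed oriented $4$-manifolds and for all closed symplectic manifolds.

Moreover, for every finite complex $K$ and every complex vector bundle $\xi$ on $K$, there are a compact complex manifold $X$ and a map $r\colon X\to K$ with a homotopy section, such that $TX$ is stably isomorphic to $r^*\xi$.
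\end{corollary}

We use several ideas from the literature. Transversals to holomorphic flows were used to generalize the Calabi--Eckmann manifolds in \cite{LN96, Me00}. The lattice in Proposition~\ref{tube} is modelled on those of Inoue \cite{In74} and Oeljeklaus and Toma \cite{OT05}. Real affine structures that cross coordinate hyperplanes, and the related hyperbolic actions of $\R^n$, appear in \cite{ST83, ZM14}. The unipotent group of Section~3 is of the type introduced by Nagata \cite{Na59}, and we encode vector bundles by almost flat data, in the spirit of \cite{CGM90}.

In Section~2 we define the flow and we produce its attractors, in Proposition~\ref{attractor}. In Section~3 we prove Proposition~\ref{tube}, we realize the flow inside a split affine group, and we deduce Theorem~\ref{main} and Corollary~\ref{factor}.

\section{A linear flow over the cube}

Fix $d\geq 1$ and put $p=d$. Until the statement of Proposition~\ref{attractor}, all the objects that we fix depend only on $d$.

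\subsection*{Labels}
Take a maximal $\eta$-separated subset of a closed Riemannian $d$-manifold. If $\eta$ is small, the open $\eta$-balls centered at its points form a cover by convex sets. By comparing volumes, the number of centers in any ball of radius $10\eta$ is bounded in terms of $d$. So there are numbers $m$ and $m'$, depending only on $d$, such that for all small $\eta$:
\begin{itemize}
\item the nerve of the cover has dimension at most $m$;
\item its simplices can be colored with $m'$ colors in such a way that two distinct simplices have different colors whenever there is a simplex comparable, under inclusion, with both of them.
\end{itemize}
We may assume $m'\geq 2d+m+6$. Put $\epsilon=1/(4m+4)$.

Choose a finite set $\mathcal Z$ of isometric embeddings $\iota\colon\C^p\to\C^{2p}$, with entries in $\Q(\sqrt{-1})$, such that every orthogonal projection of rank $p$ in $\C^{2p}$ is at distance less than $\epsilon/2$ from some $\iota\iota^*$, in the operator norm. The set of \emph{labels} is
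$$I=\{0,\dots,m\}\times\{1,\dots,m'\}\times\mathcal Z,$$
and $n$ is its cardinality. For $j\in I$, the \emph{weight} $\mu_j$ is twice the first component of $j$, and $\iota_j$ is its third component. We write $P_j=\iota_j\iota_j^*$ and $g_{ij}=\iota_i^*\iota_j$.

\subsection*{The flow on the base}
On $\R^I$ consider the complete vector field
\begin{equation}\label{base}
\dot t_j=\frac{t_j(1-t_j^2)}{1+t_j^2},\qquad j\in I.
\end{equation}
Its zeros are the centers of the faces of the cube $[-1,1]^I$. They are hyperbolic, and the unstable manifold of each center is the corresponding open face.

Let $W=(\R^3)^I$, with coordinates $(u_j,v_j,w_j)$. The group $T=\R_+\times\R_+^I\times\R_+^I$ acts on $W$ by
$$(\lambda,\alpha,\beta)\cdot(u_j,v_j,w_j)=(\alpha_ju_j,\ \lambda\alpha_j\beta_jv_j,\ \beta_jw_j).$$
Let $T_0$ be the subgroup $\lambda=1$, and define $y\colon\R^I\to W$ by $y(t)=(1+t_j,\,t_j,\,1-t_j)_j$. The map $(t,\theta)\mapsto\theta\, y(t)$ from $\R^I\times T_0$ to $W$ is a local diffeomorphism. Indeed, at $y(t)$ the vectors $(u_j,v_j,0)$, $(0,v_j,w_j)$, $(1,1,-1)$ have determinant $-1-t_j^2$.

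Along an orbit $t(\tau)$ of \eqref{base} we have $y(t(\tau))=\theta(\tau)\,y(t(0))$, where $\theta(\tau)\in T$ is determined by $\theta(0)=1$ and
\begin{equation}\label{theta}
\frac{\dot\lambda}{\lambda}=1,\qquad
\frac{\dot\alpha_j}{\alpha_j}=\frac{t_j(1-t_j)}{1+t_j^2},\qquad
\frac{\dot\beta_j}{\beta_j}=-\frac{t_j(1+t_j)}{1+t_j^2}.
\end{equation}

\subsection*{The bundle}
Put $L=2m+2$, which exceeds all the weights. Let $\cB$ be the direct sum of $2n$ copies of $\C^p$, with inclusion maps $e_j,x_j\colon\C^p\to\cB$ for $j\in I$, and let $\cA=(\C^p)^I$. For $y\in W$ define $A(y)\colon\cA\to\cB$ on the $j$-th summand by
\begin{equation}\label{relation}
v_j^L\,e_j-u_j^L\,x_j-\sum_{\mu_i<\mu_j}v_j^{L-\mu_j+\mu_i}(u_jw_j)^{\mu_j-\mu_i}\,e_i\,g_{ij}.
\end{equation}
Let $T$ act on the summand $e_j$ by $\lambda^{\mu_j}$, on the summand $x_j$ by $\lambda^{\mu_j-L}\beta_j^{-L}$, and on the $j$-th summand of $\cA$ by $\lambda^{\mu_j}(\lambda\alpha_j\beta_j)^{-L}$. Comparing the three kinds of terms in \eqref{relation} gives
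\begin{equation}\label{equiv}
A(\theta y)\,\theta=\theta\,A(y),\qquad\theta\in T.
\end{equation}

Order the labels by increasing weight. Then $A(y)$ is block triangular. Since $u_j$ and $v_j$ have no common zero on $y(\R^I)$, the map $A(y(t))$ is injective. Its cokernels $\cE_t$ form a complex vector bundle $\cE$ of rank $np$ over $\R^I$. We keep the names $e_j,x_j$ for the induced maps $\C^p\to\cE_t$.

By \eqref{equiv}, the elements $\theta(\tau)$ define a linear flow on $\cE$ that covers \eqref{base}. It multiplies each $e_j$ and each $x_j$ by a scalar. By \eqref{theta}, the exponential growth rate of $e_j$ is $\mu_j$, and that of $x_j$ is at most $\mu_j-L<0$ as long as $-1\leq t_j\leq0$.

For $J\subset I$ put
$$O_J=\{t\in\R^I\mid t_j<0\text{ for }j\in J,\ t_j>-1\text{ for }j\notin J\}.$$
These open sets cover $\R^I$. Over $O_J$ we can solve the $j$-th relation for $e_j$ if $j\in J$, and for $x_j$ if $j\notin J$. So the $e_i$ with $i\notin J$, together with the $x_j$ with $j\in J$, form a block basis of $\cE$ over $O_J$. For $j\in J$ the relation reads
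\begin{equation}\label{expand}
e_j=\sum_{\mu_i<\mu_j}\Big(\frac{1-t_j^2}{t_j}\Big)^{\mu_j-\mu_i}e_i\,g_{ij}+\Big(\frac{1+t_j}{t_j}\Big)^Lx_j.
\end{equation}
All the exponents are even. Hence the scalar coefficients are positive if $-1<t_j<0$, and $e_j=0$ in $\cE_t$ if $t_j=-1$.

For $t\in[-1,1]^I$ let $\supp t=\{j\mid t_j>-1\}$. We say that $t$ is \emph{admissible} for a projection $P$ if some $t_j$ equals $1$, the labels in $\supp t$ have distinct weights, and $\|P_j-P\|<\epsilon$ for all $j\in\supp t$. In this case, let $k$ be the label of largest weight in $\supp t$, and put
$$U_t=e_k(\C^p)\subset\cE_t.$$
This subspace has dimension $p$, because $e_k$ belongs to the basis given by $J=I-\supp t$.

\begin{lemma}\label{positive}
Let $t\in O_J$ be admissible, and write $e_k=\sum_{i\notin J}e_iC_i+\sum_{j\in J}x_jC_j'$. Then
$$\iota_iC_i=c_i(\iota_k+R_i),\qquad c_i\geq0,\qquad\|R_i\|\leq2m\epsilon$$
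for all $i\notin J$. If $i$ has the largest weight among the labels not in $J$, then $c_i>0$ and $C_i$ is invertible.
\end{lemma}

\begin{proof}
The complement of $J$ is contained in $\supp t$, and it is not empty because some $t_j$ equals $1$. If $k\notin J$, then $C_k=1$ and the other $C_i$ vanish.

Suppose that $k\in J$, and apply \eqref{expand} repeatedly. Labels outside $\supp t$ give no contribution. So $C_i$ is a combination, with positive coefficients, of the products $g_{i\,i_{l-1}}\cdots g_{i_2i_1}g_{i_1k}$. Here $k,i_1,\dots,i_{l-1}$ runs over the sequences in $J\cap\supp t$ whose weights decrease and stay larger than $\mu_i$. In particular $l\leq m$, and the product $g_{ik}$ always occurs. Now
$$\iota_i\,g_{i\,i_{l-1}}\cdots g_{i_1k}=P_iP_{i_{l-1}}\cdots P_{i_1}\iota_k.$$
Each of these projections is within $2\epsilon$ of $P_k$, and $P_k\iota_k=\iota_k$. Hence the right-hand side is within $2l\epsilon$ of $\iota_k$. The lemma follows by convexity, since $2m\epsilon<1$.
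\end{proof}

\subsection*{The attractors}
Let $S$ and $Q$ be the tautological subbundle and quotient bundle on the Grassmannian of $p$-planes in $\C^{np}$. Let $Y$ be the total space of
$$\End(S)\oplus(Q^*)^{\oplus np}\oplus S.$$
The group $\GL_{np}(\C)$ acts holomorphically on $Y$. In K-theory, the tangent bundle of the Grassmannian is $S^*\otimes Q=np\,S^*-\End(S)$, while $Q^*=np-S^*$. Therefore $TY$ is stably isomorphic to $S$.

Let $\cY\to\R^I$ be the bundle with fiber $Y$ associated with $\cE$. Since $\cE$ is trivial, the vertical tangent bundle of $\cY$ is stably isomorphic to the tautological bundle. The flow on $\cE$ induces a flow on $\cY$. We compose it with the multiplication by $e^{-(L+1)\tau}$ in the fibers of the vector bundle $Y$, and we call $\zeta$ the vector field of the resulting flow.

\begin{proposition}\label{attractor}
Let $\xi$ be a complex vector bundle over a closed connected $d$-manifold $M$. There are a local diffeomorphism $\pi\colon B\to\R^I$ and a compact codimension zero submanifold $N\subset\pi^*\cY$ such that:
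\begin{enumerate}
\item $\zeta$ is transverse to $\partial N$;
\item there is a homotopy equivalence $M\to N$ that pulls the vertical tangent bundle back to a bundle stably isomorphic to $\xi$;
\item $\partial N$ is connected, and $\pi_1(\partial N)\to\pi_1(N)$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Up to stable isomorphism, $\xi_x$ is the image of an orthogonal projection $f(x)$ of rank $p$ in $\C^{2p}$, depending continuously on $x\in M$. Choose a cover of $M$ by $\eta$-balls as above, so fine that $f$ varies by less than $\epsilon/2$ on each ball. Let $\Delta$ be the set of simplices of its nerve.

For $\sigma\in\Delta$, choose a point $x_\sigma$ in the corresponding intersection of balls, and choose $\iota\in\mathcal Z$ with $\|\iota\iota^*-f(x_\sigma)\|<\epsilon/2$. The label of $\sigma$ consists of its dimension, its color and $\iota$. Put
$$K=\{t\in[-1,1]^\Delta\mid\supp t\text{ is a chain of simplices, and some }t_\sigma=1\}.$$
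This is a union of faces of the cube, of dimension at most $m$. Projection from $(-1,\dots,-1)$ identifies it with the barycentric subdivision of the nerve. By the nerve theorem there is a homotopy equivalence $h\colon K\to M$ such that $h(t)$ lies in the intersection of balls given by the smallest simplex of $\supp t$.

Define $\ell\colon K\to[-1,1]^I$ by letting $\ell(t)_j+1$ be the sum of the numbers $t_\sigma+1$ over the simplices with label $j$. This map sends each cube of $K$ isomorphically onto a face, and $\ell(t)$ is admissible for $f(h(t))$. By the choice of the colors, $\ell$ is injective on each open set $\{t_\sigma>-1\}$.

Being locally injective, $\ell$ extends to a local diffeomorphism $\pi\colon B\to\R^I$ of a manifold $B\supset K$. To see this, choose $\delta,\delta'>0$ such that points of $K$ at distance between $\delta$ and $2\delta$ have images more than $2\delta'$ apart. Then take for $B$ the set of pairs $(t,z)\in K\times\R^I$ with $|z-\ell(t)|<\delta'$, where $(t,z)$ and $(t',z)$ are identified if $t$ and $t'$ are at distance less than $\delta$.

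We pull everything back to $B$, and we omit $\ell$ and $\pi$ from the notation. The pulled back vector fields can be made complete by rescaling them away from $K$. For $t\in K$, let $\hat t\in\pi^*\cY$ be the point of the zero section that lies over the plane $U_t$, and put $\hat K=\{\hat t\mid t\in K\}$. We show that $\hat K$ is an attractor.

Let $c$ be the center of a cube of $K$. The fiber $\cE_c$ has the basis formed by the $e_j$ with $c_j\geq0$ and the $x_j$ with $c_j=-1$. Their rates are $\mu_j$ and $\mu_j-L$ respectively. Thus $U_c$ grows strictly faster than all the other blocks, and $\hat c$ is attracting in the directions of the Grassmannian. All the rates lie in $[-L,L]$, so the factor $e^{-(L+1)\tau}$ makes $\hat c$ attracting also in the remaining vertical directions. Hence $\hat c$ is a hyperbolic zero of $\zeta$, whose index is the dimension of the cube. On the open cube the label $k$ is constant, so $t\mapsto\hat t$ is a smooth invariant section there. Its image is therefore the unstable manifold of $\hat c$.

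Let $t\neq c$ be a point of this open cube. Its orbit converges to the center $c'$ of a proper face. Put $J=\{j\mid t_j<0\}$. The whole orbit and $c'$ lie in $O_J$, where the flow is diagonal in the basis attached to $J$. The fastest block is $e_i$, where $i$ has the largest weight outside $J$, and it spans $U_{c'}$. By Lemma~\ref{positive}, $U_t$ projects isomorphically onto this block. It follows that the orbit of $\hat t$ converges to $\hat c'$.

We can now add the cubes of $K$ one at a time, in order of dimension, as in \cite{Sm61}. Suppose that a compact invariant set is asymptotically stable, and that its basin contains the unstable manifold of a hyperbolic zero, apart from the zero itself. Then the union of the set and the unstable manifold is again compact and asymptotically stable. Indeed, a small sphere in the unstable manifold enters any given neighborhood of the set in bounded time, and an orbit that starts very near the zero either converges to it or passes very near this sphere.

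We conclude that $\hat K$ is compact and asymptotically stable. The projection $\hat K\to K$ is a continuous bijection, hence a homeomorphism. In particular, the spaces $U_t$ form a continuous vector bundle $U$ over $K$.

Next we identify $U$. Over $O_J$, define $\Theta_J\colon\cE\to\C^{2p}$ by $\Theta_Je_i=\iota_i$ for $i\notin J$ and $\Theta_Jx_j=0$ for $j\in J$. Combine these maps by a partition of unity into a map $\Theta\colon\cE\to\C^{2p}$. By Lemma~\ref{positive}, at each $t\in K$ the map $\Theta e_k$ is a positive multiple of a map within $2m\epsilon$ of $\iota_k$. Since $\|f(h(t))-P_k\|<\epsilon$ and $(2m+1)\epsilon<1$, the composition $f(h(t))\,\Theta$ is injective on $U_t$. It defines an isomorphism $U\cong h^*\xi$.

A compact asymptotically stable set has a proper smooth Lyapunov function on its basin \cite{Wi69}. Let $N$ be a sublevel set of such a function for $\hat K$. Then (1) holds. The flow pushes $N$ into arbitrarily small neighborhoods of $\hat K$, which is a compact polyhedron and hence a neighborhood retract. So $\hat K\subset N$ is a homotopy equivalence, and (2) follows from $U\cong h^*\xi$.

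Finally, the flow identifies $N-\hat K$ with $\partial N\times[0,\infty)$. The set $\hat K$ is a finite union of smooth cells of codimension at least three, so (3) holds by general position.
\end{proof}

\section{Construction of the complex structures}

\begin{proof}[Proof of Proposition~\ref{tube}]
Let $G$ act on $V\otimes\C$ by $z\mapsto g'z+\sqrt{-1}\,g(0)$, where $g'$ is the linear part of $g$, and let $V$ act by real translations. This gives a holomorphic action of
$$V\rtimes G=\cU(\R)\rtimes\R_+^r$$
on $(V\otimes\C)\times Y$, where $\cU=V\rtimes G_u$ is a unipotent group over $\Q$. The imaginary part $V\otimes\C\to V$ is $G$-equivariant, and its fibers are the orbits of $V$.

Let $\vartheta>1$ be the real root of $x^3-x-1$, and let $\vartheta'$ be a non-real root, for which we fix a logarithm. Form the simply connected solvable group
$$H=\big(\cU(\R)\times\cU(\C)\big)\rtimes\R^r,$$
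where $a\in\R^r$ acts on the two factors through the torus elements $\vartheta^a\in\R_+^r$ and $(\vartheta')^a\in(\C^*)^r$.

Choose a faithful representation of $\cU\rtimes\mathbf G_m^r$ over $\Q$ in which the torus is diagonal. Let $\Lambda_0$ be the group of the elements of $\cU$ with entries in $\Z[\vartheta]$. The two embeddings of $\Q(\vartheta)$ make $\Lambda_0$ a cocompact lattice in $\cU(\R)\times\cU(\C)$, because it is an arithmetic subgroup of a unipotent group over $\Q$, see \cite[Chapter II]{Ra72}. Since $\vartheta$ is a unit, $\Z^r$ normalizes $\Lambda_0$. So $\Lambda=\Lambda_0\rtimes\Z^r$ is a cocompact lattice in $H$, and we put $\Sigma=\Lambda\backslash H$.

The group $H$ acts holomorphically on
$$Z=(V\otimes\C)\times Y\times\cU(\C).$$
On the first two factors it acts through its quotient $V\rtimes G$. On the last one, $\cU(\R)$ acts trivially, $\cU(\C)$ acts by left translations, and $\R^r$ acts by the automorphisms above.

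If $s=(s_V,s_Y)\colon X\to V\times Y$ is a transversal, then
\begin{equation}\label{develop}
X\times H\to Z,\qquad(x,\gamma)\mapsto\gamma\cdot\big(\sqrt{-1}\,s_V(x),\,s_Y(x),\,1\big)
\end{equation}
is an equivariant local diffeomorphism. The complex structure of $Z$ pulls back to a left-invariant one on $X\times H$, which descends to $X\times\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first realize the vector field $\zeta$ inside a split affine group.

The entries of $A(y)$ can be made affine in $y$ by Higman's linearization trick \cite{Hi40}. Suppose that a relation in the $j$-th block contains a term $y_1y_2\cdots y_l\,b$ with $l\geq2$, where $y_1,\dots,y_l$ are coordinates of $W$ and $b\colon\C^p\to\cB$ is constant. Add to the $j$-th block a new generator $b'$ and the new relation $b'-y_1b$, and replace the term by $y_2\cdots y_l\,b'$. Give the new summands the characters of $T$ for which \eqref{equiv} remains true. This does not change the cokernel or the action of $T$ on it.

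After finitely many steps we have
$$\cA=\bigoplus_j\cA_j\otimes\C^p,\qquad\cB=\bigoplus_j\cB_j\otimes\C^p,$$
with $\cA_j,\cB_j$ real vector spaces and $\dim\cB_j=\dim\cA_j+1$. The map $A(y)$ is affine in $y$ and block upper triangular. Its diagonal blocks have the form $A_j(y)\otimes1$, where $A_j(y)$ is real, and is injective for $y=y(t)$.

Write $\C^{np}=\bigoplus_j\C^p$. Let $\cF$ be the real vector space of the block upper triangular maps $\C^{np}\to\cB$ whose diagonal blocks have the form $b_j\otimes1$ with $b_j\in\cB_j$. Define in the same way the space $\cG$ of maps $\C^{np}\to\cA$. Let $D\subset\GL_{np}(\C)$ be the group of block upper triangular matrices whose diagonal blocks are positive scalars. Then $\dim\cF=\dim\cG+\dim D$.

The group $G=\cG\rtimes(D\times T)$ acts on $V=W\times\cF$ by
$$\Psi\cdot(y,\Phi)=(y,\Phi+A(y)\Psi),\qquad
b\cdot(y,\Phi)=(y,\Phi b^{-1}),\qquad
\theta\cdot(y,\Phi)=(\theta y,\theta\Phi),$$
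for $\Psi\in\cG$, $b\in D$ and $\theta\in T$. It is a split affine group, since $A$ is affine, the $g_{ij}$ have entries in $\Q(\sqrt{-1})$, and all the characters have integer exponents. We let $G$ act on $Y$ as follows: $\cG$ acts trivially, $D$ acts as a subgroup of $\GL_{np}(\C)$, and $T$ multiplies the fibers by $\lambda^{-L-1}$. Let $G_0\subset G$ be the kernel of the character $\lambda$.

Since $\R^I$ is contractible, we can choose smooth vectors $b_j(t)\in\cB_j$ outside the image of $A_j(y(t))$. The block diagonal map $\Phi(t)\in\cF$ with blocks $b_j(t)\otimes1$ induces an isomorphism $\C^{np}\to\cE_t$, and so it identifies $\cY$ with $\R^I\times Y$. Define
$$s\colon\cY\to V\times Y,\qquad s(t,z)=(y(t),\Phi(t),z).$$

For fixed $t$, the group $\cG\rtimes D$ acts freely on the orbit of $\Phi(t)$, because $A(y(t))$ is injective. By the dimension count above, this orbit is open in $\cF$. As $y$ is a transversal for $T_0$, it follows that $s$ is a transversal for $G_0$.

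The orbits of $\cG\rtimes D$ near the image of $s$ are the points of the bundle with fiber $Y$ associated with the cokernel of $A$, and $T$ acts on this bundle in the way used to define $\zeta$. Hence $ds(\zeta)$ agrees, modulo the tangent spaces to the $G_0$-orbits, with the generator of the one-parameter subgroup $(e^\tau,1,1)$ of $T$. Consequently, \emph{every immersed hypersurface of $\cY$ transverse to $\zeta$ is a transversal for $G$.}

Let $\Sigma=\Lambda\backslash H$ be the solvmanifold of Proposition~\ref{tube} for this group, with its left-invariant framing. Put
$$q=n+\dim_\R Y-d,\qquad F'=S^{q-1}\times\Sigma,\qquad F_d=F'\times T^2,$$
where the sphere is stably framed as the boundary of the disk $D^q$, and $T^2$ is an elliptic curve. These manifolds depend only on $d$.

\smallskip
We prove (1). We may assume that $M$ is connected, and it is enough to treat $M\times F'$. Let $\xi$ be the complex vector bundle given by the stable complex structure of $M$, and let $N$ be as in Proposition~\ref{attractor}. Then $\partial N$ is a closed transversal for $G$, so $\partial N\times\Sigma$ is a compact complex manifold.

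Let $\mathfrak h_0$ be the Lie algebra of the kernel of $\lambda$ in $H$. Since $s$ is a transversal for $G_0$, the formula \eqref{develop} identifies $TN\oplus\mathfrak h_0$ with the pullback of $TZ$. This is a stable complex structure on $N$, whose underlying bundle is stably the vertical tangent bundle. Along $\partial N$, the line spanned by $\zeta$ corresponds to the remaining direction in the Lie algebra of $H$. Therefore the complex structure of $\partial N\times\Sigma$ induces the boundary of the product stable complex structure on $N\times\Sigma$.

We have $\dim N=d+q$ and $q\geq d+6$. So the homotopy equivalence $M\to N$ can be taken to be an embedding into the interior. Let $\nu$ be its normal bundle. By Proposition~\ref{attractor}(2), $TM\oplus\nu$ with its stable complex structure is stably isomorphic to $\xi$. This isomorphism determines a stable trivialization of $\nu$, for which the structure of $N$ induces the given one on $M$. As $q\geq d+2$, it comes from an actual trivialization. We get a tubular neighborhood $M\times D^q\subset N$ on which the stable complex structure is the product one.

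Let $C$ be the closure of $N-(M\times D^q)$. By general position and Proposition~\ref{attractor}(3), both boundary components of $C$ have the same fundamental group as $C$ and $N$. By excision, $H_*(C,M\times S^{q-1})=H_*(N,M)=0$ with coefficients in the group ring. By duality, $C$ is an $h$-cobordism from $M\times S^{q-1}$ to $\partial N$.

The Whitehead torsion of $C\times\Sigma$ is the image of $\chi(\Sigma)$ times the torsion of $C$ \cite{KS65}. It vanishes, since $\Sigma$ is parallelizable. By the $s$-cobordism theorem \cite{Mi66}, $C\times\Sigma$ is a product. Thus
$$\partial N\times\Sigma\cong M\times S^{q-1}\times\Sigma=M\times F'.$$
The stable complex structure of $C\times\Sigma$ is a homotopy between those of its two ends, and this proves (1).

\smallskip
We prove (2). If $d$ is even, then $q-n=2a$ for some integer $a\geq0$. Keep $G$ and $V$, and replace $Y$ by $\C^a$, where $G$ acts by $\lambda^{-1}$. As before, $\R^I\times\C^a$ is a transversal for $G_0$. The induced flow has a sink at $t=(1,\dots,1)$, $z=0$, and a small sphere $S^{q-1}$ around it is a transversal for $G$. Since $\Sigma$ does not depend on $Y$, we obtain a complex structure $J'$ on $F'=S^{q-1}\times\Sigma$. Its stable structure is the boundary of a structure on $D^q\times\Sigma$ pulled back from $D^q$. Up to a reflection of the sphere, it is therefore the one given by the framing.

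Let $(M,J)$ be almost complex of dimension $d$, and put $X=M\times F'$, of dimension $2l$. By (1), $X$ has a complex structure $J''$ that is stably homotopic to $J\times J'$. The stabilization map $\SO(2l+2)/\mathrm U(l+1)\to\SO/\mathrm U$ is $(2l+1)$-connected. Hence $J''$ and $J\times J'$ become homotopic on $TX\oplus\C$, and so they become homotopic on $X\times T^2$. We take for $J_F$ the product of $J'$ with the complex structure of $T^2$.
\end{proof}

It remains to prove Corollary~\ref{factor}.

\begin{proof}[Proof of Corollary~\ref{factor}]
If $M\times F$ is complex, then the restriction of its tangent bundle to $M\times\{\mathrm{pt}\}$ is a stable complex structure on $M$. The converse is Theorem~\ref{main}(1). A symplectic manifold is almost complex. For a closed oriented $4$-manifold, the only obstruction to a stable complex structure is the integral Stiefel--Whitney class $W_3$, which vanishes.

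For the last statement, replace $K$ by a regular neighborhood in some Euclidean space, and let $M$ be the boundary of the disk bundle of $\xi\oplus\R$ over it, with the corners smoothed. The projection $M\to K$ has a section, and $TM$ is stably the pullback of $\xi$. Take $X=M\times F_d$, with $d=\dim M$.
\end{proof}

\begin{remark}
The manifolds $M\times F_d$ are not K\"ahler, and not even symplectic, because they have a spherical factor of dimension greater than two. The dimension of $F_d$ is very large, and we made no attempt to reduce it. The argument uses the infinite fundamental group of $\Sigma$ in an essential way. It does not decide whether $F_d$ can be simply connected, nor whether it can be a point, which for $d\geq6$ would answer Yau's question.
\end{remark}

\end{document}
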